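\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\T}{\mathcal T}
\newcommand{\vp}{\varphi}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\title{Classification of rotationally symmetric ancient compact solutions of the Yamabe flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify all rotationally symmetric ancient solutions of the Yamabe flow on $S^n$, $n\ge3$, with no assumption on their curvature, type or energy. They correspond one to one to the finite and infinite sequences of pairs of positive numbers. The finite sequences give the towers of bubbles. Every other solution, including the known type I examples, is a smooth limit of towers. For type I solutions which concentrate at no more than two points, the symmetry is automatic.
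\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge3$. Hamilton's \emph{Yamabe flow}
\begin{equation}\label{YF}
\frac{\partial g}{\partial t}=-R\,g
\end{equation}
deforms a metric within its conformal class by its scalar curvature $R$. Its forward behavior on closed manifolds is described in \cite{Ch,Y,SS,B}. For $g=u^{\frac4{n-2}}g_{S^n}$ it becomes, after time is multiplied by a constant, the fast diffusion equation
\begin{equation}\label{S}
(u^p)_t=\Delta u-c_nu\quad\text{on }S^n,\qquad p=\frac{n+2}{n-2},\quad c_n=\frac{n(n-2)}4 .
\end{equation}
Each solution shrinks to a round point at a finite time $T(u)$ \cite{Y,dPS}. We set $u=0$ for $t\ge T(u)$.

\begin{defn}
A solution is \emph{ancient} if it is smooth and positive on $S^n\times(-\infty,T(u))$. It is of \emph{type I} if $|t|\max|\mathrm{Rm}|$ stays bounded as $t\to-\infty$, and of \emph{type II} otherwise.
\end{defn}

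In dimension two, the ancient flows on the sphere are the contracting spheres and the King--Rosenau solutions \cite{DHS}. For $n\ge3$ there are many more. Besides the contracting spheres, the following are known.

\smallskip
\emph{King solutions} \cite{K}. These are explicit and of type I.

\emph{Merging traveling waves.} Daskalopoulos, del Pino, King and Sesum found a four parameter family \cite{DDKS1} and then a five parameter family \cite{DDKS2} of type I solutions; see also \cite{Hs}. For $t\ll0$ they look like a long cylinder capped by two solitons.

\emph{Towers of bubbles.} Daskalopoulos, del Pino and Sesum \cite{DDS} built type II solutions which look like two spheres joined by a thin neck, and noted that longer chains can be treated similarly.

\emph{Polygonal clusters.} Chen, Kim and Musso \cite{CKM} recently built type II solutions whose bubbles concentrate at the vertices of regular polygons.

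\smallskip
All but the last family are rotationally symmetric. The question behind these constructions is to find \emph{all} ancient solutions, a task which \cite{DDS} describes as possibly impossible. We carry it out in the rotationally symmetric class.

\medskip
Let us fix coordinates. A rotationally symmetric solution is a function $u(y,t)$ of the height $y\in[-1,1]$, and $y=\pm1$ are the \emph{poles}. Put $\nu=\frac{n-2}2$. The round metrics correspond to $u=\ell^{-\nu}$, with $\ell$ a positive affine function of $y$. The cylindrical form $\vp(x,t)=(\nu\cosh\frac x\nu)^{-\nu}u(\tanh\frac x\nu,t)$ solves
\begin{equation}\label{C}
(\vp^p)_t=\vp_{xx}-\vp,\qquad x\in\R .
\end{equation}
For $t<0$ we also write $\vp=(\frac{p-1}p|t|)^{\frac1{p-1}}w(x,\tau)$ with $\tau=-\frac p{p-1}\ln|t|$. This gives the equation studied in \cite{DDKS2},
\begin{equation}\label{R}
(w^p)_\tau=w_{xx}-w+w^p .
\end{equation}
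Its steady states include the cylinder $w=1$ and the bubble
$$B(x)=\Big(\frac{p+1}2\Big)^{\frac1{p-1}}\Big(\cosh\frac x\nu\Big)^{-\nu}.$$

Let $\A$ be the set of rotationally symmetric ancient solutions, with the topology of locally uniform convergence on $S^n\times\R$. Such convergence is smooth before the extinction time of the limit.

\begin{defn}
The \emph{bubble number} $N(u)\in[1,\infty]$ of $u\in\A$ is the limit, as $t\to-\infty$, of the ratio of its volume to the volume of a contracting sphere. We put $\A_k=\{u\in\A:N(u)=k\}$. For finite $k$, the elements of $\A_k$ are called \emph{$k$-towers}.
\end{defn}

A $k$-tower does look like a chain of $k$ spheres for $t\ll0$ (Lemma \ref{asym}). The solutions of \cite{K,DDKS1,DDKS2} have $N=\infty$. Our first result shows that the towers nevertheless generate them, along with everything else.

\begin{thm}\label{thm1}
Let $u\in\A$. Then $N(u)$ is an integer or $\infty$. Given an integer $1\le k\le N(u)$ and $k$ distinct times smaller than $T(u)$, there is exactly one $k$-tower which coincides with $u$ at both poles at these times. Moreover, $u$ is a limit of towers, smoothly on compact subsets of $S^n\times(-\infty,T(u))$.
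\end{thm}

We next attach parameters to a solution. After a time translation it belongs to one of the sets $\A_k^+=\{u\in\A_k:T(u)>0\}$. Fix once and for all distinct times $a_1=0,a_2,a_3,\dots$ which are dense in $(-\infty,0]$, and put
$$E_j=\{-1,1\}\times\{a_1,\dots,a_j\},\qquad b_j=\min(a_1,\dots,a_j)-1 .$$
For $u\in\A_k^+$ and each integer $j\le k$, let $v_j$ be the $j$-tower which equals $u$ on $E_j$. The \emph{parameters} of $u$ are $\alpha_1=u(1,0)$, $\beta_1=u(-1,0)$ and, for $1\le j<k$,
$$\alpha_{j+1}=(v_{j+1}-v_j)(1,b_j),\qquad\beta_{j+1}=(v_{j+1}-v_j)(-1,b_j).$$
Our main result says that they determine the solution, and that positivity is the only constraint on them.

\begin{thm}\label{thm2}
For each $k\in\{1,2,\dots,\infty\}$ the parameters define a homeomorphism of $\A_k^+$ onto $\big((0,\infty)^2\big)^k$, with the product topology.

Its inverse is obtained as follows. Let $v_1$ be the contracting sphere with values $\alpha_1,\beta_1$ at the poles at $t=0$. Let $v_{j+1}$ be the unique $(j+1)$-tower which equals $v_j$ on $E_j$ and exceeds it by $\alpha_{j+1},\beta_{j+1}$ at the poles at time $b_j$. Then $u=v_k$ if $k<\infty$, and $u=\lim_{j\to\infty}v_j$ if $k=\infty$.
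\end{thm}

By \cite{CKM}, not every ancient solution is symmetric. In the geometric situation of \cite{DDKS2}, however, symmetry need not be assumed.

\begin{thm}\label{thm3}
Let $u$ be any type I ancient solution of \eqref{S}. Suppose that $|t|^{-\frac1{p-1}}u$ stays bounded, as $t\to-\infty$, on compact subsets of the complement of two points. Then $u$ is rotationally symmetric after a conformal diffeomorphism, and so it is covered by Theorem \ref{thm2}.
\end{thm}

\begin{remark}[The KPP equation and the moment problem]
The construction in \cite{DDKS2} was compared there with the work of Hamel and Nadirashvili \cite{HN} on the KPP equation. Guo, Wang and Zhou \cite{GWZ} recently proved that all entire KPP solutions are limits of solutions generated by finitely many fronts. Theorem \ref{thm1} is a statement of this kind for the Yamabe flow. It is not confined to solutions lying between two constant states, and its building blocks are bubbles rather than fronts.

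Our model is the moment problem for Chebyshev systems \cite{KS}. Ancient solutions play the role of positive measures, and $k$-towers that of measures with $k$ atoms. Theorem \ref{thm1} corresponds to Gaussian quadrature, and Theorem \ref{thm2} to Stieltjes' parametrization of moment sequences. Linearity is replaced by Sturm's theory of intersections \cite{M,A}.
\end{remark}

\begin{remark}
We do not determine which infinite sequences give type I solutions, nor how to read the behavior as $t\to-\infty$ from such a sequence.
\end{remark}

The outline of the paper is as follows. In Section 2 we show that $u^{-1/\nu}$ is concave for every $u\in\A$. In Section 3 we use solutions for which this function is initially a polygon to interpolate any ancient solution. Section 4 identifies their limits with the towers. Theorems \ref{thm1} and \ref{thm2} are proved in Section 5, and Theorem \ref{thm3} in Section 6.

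\section{Concavity and intersections}

We use the following standard facts about \eqref{S}.

\begin{itemize}
\item[(F1)] A continuous positive initial datum gives a unique continuous solution, which is smooth and positive until it vanishes identically. Solutions obey the comparison principle and depend continuously on their data in the uniform norm \cite{Y,dPS,DK}.
\item[(F2)] Uniformly bounded solutions are equicontinuous on compact subsets of their domain. On a connected spatial domain, a limit is at each time either positive or identically zero. Where it is positive, the convergence is smooth \cite{DK,DGV}.
\item[(F3)] After the initial time, positive solutions are real analytic in space \cite{F}. Two solutions which coincide at one time before extinction coincide at all times \cite{LM}.
\end{itemize}

Let $V=\int u^{p+1}$, let $Q=V^{\frac2n-1}\int(|\nabla u|^2+c_nu^2)$ be the Yamabe quotient, and let $Q_0$ be its value on round metrics. Along the flow $Q\ge Q_0$ is nonincreasing, and $(V^{2/n})_t=-\frac4{n+2}Q$. Hence $N(u)$ exists and equals $\lim_{t\to-\infty}(Q/Q_0)^{n/2}$. Also, $N(u)\le k$ if and only if
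\begin{equation}\label{vol}
V(t)^{2/n}-V(t')^{2/n}\le\tfrac4{n+2}\,k^{2/n}Q_0\,(t'-t)\qquad\text{for all }t<t'.
\end{equation}
This condition passes to locally uniform limits.

Ancient solutions have $R\ge0$, by the maximum principle for $R_t=(n-1)\Delta_gR+R^2$. Therefore
\begin{equation}\label{Rpos}
u_t\le0,\qquad\vp_{xx}\le\vp,\qquad|\vp_x|\le\vp .
\end{equation}
The last inequality holds because $q=\vp_x/\vp$ satisfies $q_x\le1-q^2$ on all of $\R$.

The next lemma says that the radial sectional curvature never exceeds the tangential one. Their difference was used for the Ricci flow in \cite{AK}, and \eqref{eq-e} below is a special case of Chow's evolution of the Ricci tensor \cite{Ch}. For concavity relative to a family of explicit solutions in general, see \cite{G}.

\begin{lemma}\label{conc}
If $u\in\A$ and $t<T(u)$, then $F=u(\cdot,t)^{-1/\nu}$ is concave in $y$. It is strictly concave unless $u$ is a contracting sphere. In particular, $u(\cdot,t)$ attains its maximum at a pole.
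\end{lemma}

\begin{proof}
Put $s=x/\nu$, $f=\vp^{-1/\nu}=\nu F\cosh s$ and
$$e=f(f_{ss}-f)=\nu^2(1-y^2)FF_{yy}.$$
Equation \eqref{C} reads $p\nu^2f_t=f^2f_{ss}-\frac n2ff_s^2+\frac{n-2}2f^3$. Differentiating it gives
\begin{equation}\label{eq-e}
p\nu^2e_t=f^2e_{ss}-(n-2)ff_se_s-2nf_s^2e-(n-2)e^2 .
\end{equation}
The function $e$ is continuous on $S^n$ and vanishes at the poles. By the maximum principle, $e\le\frac{p\nu^2}{(n-2)(t-t_0)}$ for every $t_0<t$. Hence $e\le0$. If $F$ is affine on an interval, then $u$ is a contracting sphere by (F3).
\end{proof}

For a continuous $h$ on $[-1,1]$, let $Z(h)$ be its number of sign changes. Let $Z_-(h)$ be the largest $m$ such that $h$ takes the signs $-,+,-,\dots,-$ at $2m-1$ increasing points, with $Z_-(h)=0$ if $h\ge0$. Then $Z(h)\le2Z_-(h)$, and $Z(h)=Z_-(h)+Z_-(-h)-1$ if $h\not\equiv0$.

We say that $h$ has a \emph{$k$-pattern} if it takes the signs $+,-,\dots,+$ at $2k+1$ increasing points. Clearly,
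\begin{equation}\label{pat}
Z_-(h)\le k\ \text{ and }\ Z(h)\ge2k\quad\Longrightarrow\quad h\text{ has a $k$-pattern and }h(\pm1)\ge0 .
\end{equation}

A finite set $E\subset[-1,1]\times\R$ is \emph{admissible} if each of its points lies on a pole or has the largest time coordinate in $E$. We include the short proof of the version of Sturm's theorem that we need.

\begin{lemma}\label{sturm}
Let $u\in\A$, and let $v\ne u$ be a symmetric solution with continuous positive datum at time $t_0$. Suppose both are positive at time $t_*>t_0$, and put $h=u-v$.
\begin{enumerate}
\item[(i)] Let $t_0\le t<t'\le t_*$. Any alternating sequence of signs taken by $h(\cdot,t')$ at increasing points is also taken by $h(\cdot,t)$. In particular $Z$ and $Z_-$ are nonincreasing in time.
\item[(ii)] $Z(h(\cdot,t))$ is finite for $t_0<t\le t_*$. If $h$ vanishes on an admissible set $E\subset[-1,1]\times(t_0,t_*]$, then $Z(h(\cdot,t))\ge\#E$ at every time $t\ge t_0$ preceding $E$.
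\end{enumerate}
\end{lemma}

\begin{proof}
We have
$$pv^{p-1}h_t=\Delta h-c_nh-p(u^{p-1}-v^{p-1})u_t .$$
This is a linear parabolic equation for $h$ on $S^n$ with bounded coefficients. By the maximum principle, each component of $\{h\ne0\}$ in the rectangle $[-1,1]\times[t,t']$ meets the bottom side. So each of the given points is joined to the bottom by a path on which $h\neq0$. Paths of opposite signs are disjoint, hence their endpoints keep their order. This proves (i).

By (F3), $h(\cdot,t_1)$ has finitely many zeros for each $t_1\in(t_0,t_*]$. Let $y_1$ be one of them, and let $U$ be a small symmetric neighborhood of $\{y=y_1\}$ in $S^n$ with $h(\cdot,t_1)\ne0$ on $\partial U$. For all $t<t_1$ close to $t_1$, the function $h(\cdot,t)$ changes sign in $U$. Otherwise the strong maximum principle in $U\times[t,t_1]$ would give $h(y_1,t_1)\ne0$.

Hence, just before the last time of $E$, $Z$ is at least the number of points of $E$ at that time. At each earlier time $t_1$ of $E$, the sign changes of $h(\cdot,t_1)$ persist for slightly smaller $t$, and a further one appears near each pole where $h(\cdot,t_1)$ vanishes. Together with (i), this proves (ii).
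\end{proof}

The last lemma of this section will be used to remove singularities at the poles.

\begin{lemma}\label{remov}
Let $\vp>0$ solve \eqref{C} on $\R\times(-\infty,0]$. Suppose that $\vp_t\le0$ and that $\vp(x,t)\to0$ as $|x|\to\infty$ for each $t$. Then $\vp(x,t)\le C(t)e^{-|x|}$.
\end{lemma}

\begin{proof}
Fix $t_1\le0$ and a small $\delta>0$. Choose $X$ such that $\vp<\delta$ on $[X,\infty)\times[t_1-1,t_1]$. On this set put $\theta=(t_1-t)^n$, $\eta=e^{X-x}$ and $\bar\vp=\delta(\theta+2\eta-\eta^2)$. Then $\bar\vp\ge\delta$ on the parabolic boundary, and $\bar\vp-\bar\vp_{xx}=\delta(\theta+3\eta^2)$. Since $\frac{p-1}2>\frac1n$,
$$-(\bar\vp^p)_t\le C\delta^p(\theta+\eta^2)^{\frac{p-1}2+1-\frac1n}\le C\delta^p(\theta+\eta^2).$$
So $\bar\vp$ is a strict supersolution when $\delta$ is small. For $t<t_1$ it stays away from zero as $x\to\infty$, whereas $\vp\to0$. Hence $\vp$ cannot touch it, and $\vp(x,t_1)\le2\delta e^{X-x}$. The other end is the same.
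\end{proof}

\section{The polygonal solutions}

A solution starting at time $t_0$ is called \emph{$k$-polygonal} if
$$v(\cdot,t_0)=\big(\min(\ell_1,\dots,\ell_k)\big)^{-\nu}$$
for some positive affine functions $\ell_j$ on $[-1,1]$, not necessarily distinct.

\begin{lemma}\label{poly}
Let $v$ be $k$-polygonal.
\begin{enumerate}
\item[(i)] For every $u\in\A$ we have $Z_-(u-v)\le k$, as long as both are positive.
\item[(ii)] At each time, $v$ attains its maximum at a pole.
\item[(iii)] Inequality \eqref{vol} holds for $v$ when $t_0\le t<t'$.
\end{enumerate}
\end{lemma}

\begin{proof}
At time $t_0$ the set $\{u<v\}$ is the union of the sets $\{u^{-1/\nu}>\ell_j\}$. These are intervals by Lemma \ref{conc}, so (i) follows from Lemma \ref{sturm}(i).

If (ii) fails, there is a spatially constant $u\in\A$ for which $u-v$ takes the signs $+,-,+$. It does so at time $t_0$ as well, which contradicts the concavity of $\min\ell_j$.

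For (iii), discard repetitions among the $\ell_j$. Let $\Omega_j\subset S^n$ be the set where $\ell_j$ is smallest, and let $V_j=\int_{\Omega_j}\ell_j^{-n}$ be its volume. We have $(c_n-\Delta)\ell_j^{-\nu}=\kappa_j\ell_j^{-p\nu}$ with $\kappa_j(\int_{S^n}\ell_j^{-n})^{2/n}=Q_0$. The datum $v(\cdot,t_0)$ is the maximum of the functions $\ell_j^{-\nu}$, so the singular part of its Laplacian is nonnegative. Therefore, at time $t_0$,
$$\int(|\nabla v|^2+c_nv^2)\le\sum_j\kappa_jV_j\le Q_0\sum_jV_j^{1-\frac2n}\le Q_0\,k^{\frac2n}V^{1-\frac2n}.$$
Now approximate the datum by smooth ones, uniformly and in $H^1$, and use the monotonicity of $Q$.
\end{proof}

The spatial maximum of a solution is nonincreasing in time. Thus Lemmas \ref{conc} and \ref{poly}(ii), together with (F2), give the following compactness property.

\begin{itemize}
\item[(C)] Consider a sequence of elements of $\A$, or of polygonal solutions whose starting times tend to $-\infty$. Suppose that there are arbitrarily negative times at which its values at both poles are bounded. Then a subsequence converges locally uniformly on $S^n\times\R$, either to $0$ or to an element of $\A$.
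\end{itemize}

The next proposition is the main step in the construction.

\begin{prop}\label{quad}
Suppose that $u\in\A$ is not a contracting sphere. Let $E\subset[-1,1]\times(t_0,T(u))$ be an admissible set of $2k$ points. Then some $k$-polygonal solution starting at $t_0$ equals $u$ on $E$.
\end{prop}

\begin{proof}
Let $\mathcal P\subset\R^{2k}$ be the open set of $k$-tuples $\ell=(\ell_1,\dots,\ell_k)$ of positive affine functions with strictly decreasing slopes, such that each $\ell_j$ is the strict minimum somewhere. Let $v_\ell$ be the corresponding solution, and let $F=u(\cdot,t_0)^{-1/\nu}$, which is strictly concave.

We deform the set $E$. Let $t_*$ be its last time. Start with $2k$ points $(y_i,t_0)$, where $-1<y_1<\dots<y_{2k}<1$, and raise them together to time $t_*$. Then slide them to $E$, keeping their order, along the arc
$$\big([-1,1]\times\{t_*\}\big)\cup\big(\{\pm1\}\times(t_0,t_*]\big).$$
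This gives admissible sets $E^\lambda$, $0\le\lambda\le1$, with $E^1=E$. By (F1), the map
$$G_\lambda(\ell)=(v_\ell-u)\big|_{E^\lambda}\in\R^{2k}$$
is continuous in $(\ell,\lambda)$.

We claim that its zero set is compact in $\mathcal P\times[0,1]$. Let $\ell$ be any $k$-tuple of positive affine functions with $G_\lambda(\ell)=0$. By Lemma \ref{sturm}(ii), or directly if $\lambda=0$, the function $F-\min\ell_j$ has at least $2k$ zeros. Each line meets the graph of $F$ at most twice. So each $\ell_j$ is a chord of this graph, and it is the strict minimum at both of its intersection points. Chords and tangents of the graph form a compact family of affine functions, all positive on $[-1,1]$. Hence a sequence of zeros has a convergent subsequence. Its limit is again a zero, and lies in $\mathcal P$ by what we just showed. This proves the claim.

The only zero of $G_0$ is the tuple in which $\ell_j$ is the chord over $[y_{2j-1},y_{2j}]$. Near it, $G_0$ is a local diffeomorphism. Hence $G_0$ has Brouwer degree $\pm1$, and so does $G_1$. In particular $G_1$ has a zero.
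\end{proof}

Let $\T_k$ be the set of $v\in\A$ which are locally uniform limits of $k$-polygonal solutions with starting times tending to $-\infty$. It contains the contracting spheres. It is invariant under translations in $x$, because these preserve the family of round metrics.

\begin{prop}\label{Tk}
Let $u\in\A$ and let $E\subset[-1,1]\times(-\infty,T(u))$ be an admissible set of $2k$ points.
\begin{enumerate}
\item[(i)] Every $v\in\T_k$ satisfies $N(v)\le k$. As long as $u$ and $v$ are positive, $Z_-(u-v)\le k$.
\item[(ii)] There is $v\in\T_k$ with $v=u$ on $E$.
\item[(iii)] If such a $v$ differs from $u$, then at all times preceding $E$ the function $u-v$ has a $k$-pattern and is positive at both poles.
\item[(iv)] Two elements of $\T_k$ which are positive and equal on $E$ coincide.
\end{enumerate}
\end{prop}

\begin{proof}
Part (i) follows from Lemma \ref{poly} by passing to the limit.

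In (ii), if $u$ is a contracting sphere take $v=u$. Otherwise apply Proposition \ref{quad} and let $t_0\to-\infty$. By Lemma \ref{poly}(i), Lemma \ref{sturm}(ii) and \eqref{pat}, the polygonal solutions do not exceed $u$ at the poles at times preceding $E$. So (C) gives a limit, which equals $u>0$ on $E$.

In (iii), the same reasoning gives the $k$-pattern and $u\ge v$ at the poles. Equality at a pole would add a point to $E$ and force $2k+1$ sign changes at earlier times, contrary to (i).

In (iv), if the two solutions were distinct, (iii) would make each of them larger than the other at the poles.
\end{proof}

\section{The towers of bubbles}

We show in this section that $\T_k$ consists exactly of the solutions with $N\le k$, and that $\A_k$ is a manifold.

\begin{lemma}\label{asym}
If $u\in\A$ and $k=N(u)<\infty$, then $k$ is an integer. There are points $x_j(\tau)$ such that, as $\tau\to-\infty$,
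$$\Big\|w(\cdot,\tau)-\sum_{j=1}^kB(\cdot-x_j(\tau))\Big\|_{C^1(\R)}\to0,\qquad|x_i-x_j|\to\infty\quad(i\ne j).$$
\end{lemma}

\begin{proof}
By definition, $\int w^{p+1}dx\to k\int B^{p+1}dx$. We use the gradient structure of \eqref{R} in $H^{-1}$. Let $\|\cdot\|$ be the norm of $H^1(\R)$, and put
$$\zeta=(1-\partial_x^2)^{-1}w^p,\qquad\mathcal E=\frac p{p+1}\int w^{p+1}-\frac12\|\zeta\|^2 .$$
Then $\zeta_\tau=\zeta-w$, and
$$\mathcal E_\tau=-\|\zeta_\tau\|^2,\qquad\tfrac12\big(\|\zeta_\tau\|^2\big)_\tau=\|\zeta_\tau\|^2-p\int w^{p-1}w_\tau^2\le\|\zeta_\tau\|^2 .$$
Since $\|\zeta\|\le C\|w\|_{L^{p+1}}^p$, both $\|\zeta\|$ and $\mathcal E$ are bounded as $\tau\to-\infty$. Hence
$$\|\zeta_\tau(\tau)\|^2\le C\big(\mathcal E(\tau-1)-\mathcal E(\tau)\big)\to0 .$$
Thus $w$ is bounded in $H^1$, and $w_{xx}-w+w^p\to0$ in $H^{-1}$.

By concentration compactness \cite{L,BC}, every nonnegative sequence with these two properties has a subsequence which is, up to $o(1)$ in $H^1$, a sum of translates of $B$ with mutually diverging centers. Their number must be $k$. This proves the lemma with $H^1$, and hence $L^\infty$, in place of $C^1$. Finally, the error $h$ satisfies $h_{xx}\le C$ by \eqref{Rpos}, so $\|h_x\|_\infty\le C\|h\|_\infty^{1/2}$.
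\end{proof}

In particular, $k$-towers with $k\ge2$ are of type II. Indeed, at a minimum of $w$ between two bubbles the tangential curvature is a constant multiple of $|t|^{-1}w^{1-p}$, and $w\to0$ there.

\begin{lemma}\label{rank}
We have $\T_k=\{u\in\A:N(u)\le k\}$.
\end{lemma}

\begin{proof}
One inclusion is Proposition \ref{Tk}(i). Conversely let $N(u)\le k$, and let $v\in\T_k$ equal $u$ on an admissible set of $2k$ points. Suppose that $v\ne u$, and let $w,\tilde w$ be the rescaled forms of $u,v$.

By Proposition \ref{Tk}(iii), $w-\tilde w$ has a $k$-pattern at some negative time. For small $\varepsilon>0$, so does each of the $k^2+1$ functions
$$h=w-\tilde w(\cdot-\sigma,\tau),\qquad\sigma\in\{0,2\varepsilon,\dots,2k^2\varepsilon\}.$$
By Proposition \ref{Tk}(i) and Lemma \ref{sturm}, at all earlier times each $h$ has exactly $2k$ zeros, all of them sign changes. So $\{h>0\}$ consists of $k+1$ intervals whose ends move continuously. In total we get $K=(k+1)(k^2+1)$ intervals $I=I(\tau)$.

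Let $\omega=1/\cosh(x/2)$, so that $\omega''\le\omega/4$. For each interval put
$$m_I(\tau)=\int_I\big(w^p-\tilde w(\cdot-\sigma)^p\big)\,\omega\,dx .$$
These quantities are positive, and bounded as $\tau\to-\infty$. We differentiate, use \eqref{R} and integrate by parts twice. The boundary terms are nonpositive, so $m_I'\le m_I-\frac34\int_Ih\,\omega$. Therefore
\begin{equation}\label{mI}
(\ln m_I)'\le1\ \text{ always},\qquad(\ln m_I)'\le1-\tfrac3{4p}\delta^{1-p}\ \text{ if }w\le\delta\text{ on }I .
\end{equation}
Fix $\delta$ with $\frac3{4p}\delta^{1-p}=K+1$, and then $L$ with $kB(L)<\delta$.

We claim that for every $\tau\ll0$ we have $w\le\delta$ on at least one of the $K$ intervals. Let $x_i$ and $\tilde x_j$ be the centers of $w$ and $\tilde w$ given by Lemma \ref{asym}. There are at most $k^2$ differences $x_i-\tilde x_j$, so one of our shifts $\sigma$ is at distance at least $\varepsilon$ from all of them. Consider $h$ for this shift. On $[-L,L]$, the function $h(x_i+\cdot)$ is $C^1$ close to $B$, or to $B-B(\cdot-d)$ with $|d|\ge\varepsilon$. These functions form a compact family, and each has at most one zero, which is simple. So $h$ has at most one zero in $[x_i-L,x_i+L]$, and at most one interval of $\{h>0\}$ meets this window. There are at most $k$ windows and $k+1$ intervals. Hence one interval misses all the windows, and $w\le\delta$ on it.

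By \eqref{mI} and the claim, $(\sum_I\ln m_I)'\le-1$ for $\tau\ll0$. Thus $\prod_Im_I\to\infty$ as $\tau\to-\infty$, a contradiction. So $u=v\in\T_k$.
\end{proof}

\begin{prop}\label{interp}
Let $u\in\A$ with $N(u)\ge k$, and let $E\subset[-1,1]\times(-\infty,T(u))$ be an admissible set of $2k$ points. There is a unique $k$-tower $\Pi_Eu$ which equals $u$ on $E$. It depends continuously on $(u,E)$. If $N(u)>k$, then $\Pi_Eu<u$ at both poles at all times preceding $E$.
\end{prop}

\begin{proof}
By Proposition \ref{Tk} and Lemma \ref{rank}, there is a unique $v\in\A$ with $N(v)\le k$ and $v=u$ on $E$. If $N(v)\le k-1$, then $v\ne u$ and $Z(u-v)\le2k-2$, contrary to Lemma \ref{sturm}(ii). So $N(v)=k$. The last assertion is Proposition \ref{Tk}(iii). It allows us to apply (C) when $(u,E)$ runs through a convergent sequence. By \eqref{vol} and uniqueness there is only one possible limit, which proves continuity.
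\end{proof}

The King solutions will serve as reference solutions. In the variables of \eqref{R} they have the form
$$w^{1-p}=\xi(\tau)+\zeta(\tau)\cosh((p-1)x),$$
with $\xi\to1$ and $\zeta\to0^+$ as $\tau\to-\infty$; see \cite{K} and \cite[Section 2]{DDKS2}. They belong to $\A_\infty$, and their translates in $\tau$ approximate the cylinder $w=1$ on compact sets.

\begin{lemma}\label{king}
Let $u\in\A_k$ with $k<\infty$. For every $t_1\ll0$ there is a King solution $\chi$ such that $(\chi-u)(\cdot,t_1)$ has a $k$-pattern at points of $(-1,1)$. Moreover, $\A_k$ is a nonempty topological manifold of dimension $2k$.
\end{lemma}

\begin{proof}
Since $B(0)>1$, Lemma \ref{asym} shows that $1-w$ has a $k$-pattern at all very negative times. At a fixed such time, the pattern survives when $1$ is replaced by a King solution $\chi$ close enough to the cylinder.

Let $v\in\A_k$ be close to $u$. Then $(\chi-v)(\cdot,t_1)$ also has a $k$-pattern. By Proposition \ref{Tk}(i) and Lemma \ref{sturm}(ii), it has exactly $2k$ zeros $-1<y_1<\dots<y_{2k}<1$. They are sign changes, so they depend continuously on $v$. By Proposition \ref{interp}, the map $v\mapsto(y_1,\dots,y_{2k})$ has the continuous local inverse
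$$(y_1,\dots,y_{2k})\mapsto\Pi_{\{y_1,\dots,y_{2k}\}\times\{t_1\}}\,\chi .$$
So it is a chart. Finally, $\A_k$ contains $\Pi_E\chi$ for every King solution $\chi$ and every $E$ as in Proposition \ref{interp}.
\end{proof}

\section{The classification}

It remains to show that one bubble can be added to any tower, with two freely prescribed parameters. Since $a_1=0$, the map $\Pi_{E_k}$ sends solutions with $T>0$ and $N\ge k$ into $\A_k^+$.

\begin{prop}\label{ext}
Let $k\ge1$. For $u\in\A_{k+1}^+$ put $v=\Pi_{E_k}u$ and
$$\Phi(u)=\big(v,\ (u-v)(1,b_k),\ (u-v)(-1,b_k)\big).$$
Then $\Phi$ is a homeomorphism of $\A_{k+1}^+$ onto $\A_k^+\times(0,\infty)^2$.
\end{prop}

\begin{proof}
The set $\A_1^+=\T_1\cap\{T>0\}$ consists of contracting spheres. These are parametrized by their two pole values at $t=0$, so $\A_1^+$ is connected. By induction on $k$ we may assume that $\A_k^+$ is connected.

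By Proposition \ref{interp}, $\Phi$ is continuous and has values in the stated set. It is injective, because $\Phi(u)$ determines $u$ on an admissible set of $2k+2$ points. Its domain is nonempty by Lemma \ref{king} and a time translation. Domain and target are manifolds of dimension $2k+2$, so $\Phi$ is open by invariance of domain. It therefore suffices to prove that $\Phi$ is proper.

Suppose that $\Phi(u_i)\to(v,\alpha,\beta)$ with $v\in\A_k^+$ and $\alpha,\beta>0$. We pass to subsequences without further mention.

\smallskip
\emph{Step 1: a limit away from the poles.} The pole values of $u_i$ at time $b_k$ are bounded. By Lemma \ref{conc} and (F2), $u_i$ converges locally uniformly on $S^n\times(b_k,\infty)$. The limit equals $v$ on $E_k$, so it is positive at $t=0$.

By \eqref{vol}, the volumes of $u_i$ are bounded at each time. Together with \eqref{Rpos}, this bounds the cylindrical forms $\vp_i$ from above and below on compact subsets of $\R\times(-\infty,0]$. So they converge there to a positive solution $\vp$ of \eqref{C}. It satisfies \eqref{Rpos} and has finite volume, hence it tends to zero as $|x|\to\infty$. By Lemma \ref{remov}, its spherical form $u$ is bounded at each time, and $u\ge\min u(\cdot,0)>0$ for $t\le0$.

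Fix $t_0<0$. The function $u(\cdot,t_0)^{-1/\nu}$ is concave, so $u(\cdot,t_0)$ extends continuously to the poles. The solution of \eqref{S} with this datum coincides with $u$, by the $L^1$ contraction principle for exponentially decaying solutions of \eqref{C}. Thus $u\in\A$, and $u=v$ on $E_k$.

Fatou's lemma and \eqref{vol} give $m:=N(u)\le k+1$. By Proposition \ref{Tk}(iv) and Lemma \ref{rank}, either $m=k+1$ or $u=v$.

\smallskip
\emph{Step 2: convergence at the poles.} By Lemma \ref{king}, choose $t_1<b_k$ and a King solution $\chi$ such that $(\chi-u)(\cdot,t_1)$ has an $m$-pattern at interior points. For large $i$, so does $(\chi-u_i)(\cdot,t_1)$. Recall that $Z_-(\chi-u_i)\le k+1$.

Suppose that $u=v$, so that $m=k$. Then $u_i(\cdot,t_1)$ cannot exceed $\chi(\cdot,t_1)$ at both poles, since this would give $Z_-\ge k+2$. Say $u_i(1,t_1)\le\chi(1,t_1)$ for all $i$. By concavity,
$$u_i(y,t_1)^{-1/\nu}\ge\tfrac{1+y}2\,u_i(1,t_1)^{-1/\nu}.$$
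So $u_i$ is uniformly bounded near the pole $y=1$ for $t\ge t_1$. By (F2), $u_i(1,b_k)\to u(1,b_k)=v(1,b_k)$. This contradicts $\alpha>0$.

Hence $m=k+1$. By Lemma \ref{sturm}(i) and \eqref{pat}, $u_i\le\chi$ at both poles for all $t\le t_1$. By (C), $u_i\to u$ in $\A_{k+1}^+$. So $\Phi$ is proper.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
For finite $k$ the theorem follows from Proposition \ref{ext} by induction, because $\Pi_{E_j}\Pi_{E_{j+1}}u=\Pi_{E_j}u$.

Let $k=\infty$. By Proposition \ref{interp}, the parameters of $u\in\A_\infty^+$ are positive and depend continuously on $u$. They determine all the $v_j$, and hence the values of $u$ on $\bigcup_jE_j$. We note that
\begin{equation}\label{det}
\text{two elements of $\A$ with $T>0$ which agree on $\textstyle\bigcup_jE_j$ coincide.}
\end{equation}
Indeed, their difference vanishes at infinitely many pole points with $-1\le t\le0$. By Lemma \ref{sturm}(ii) this is impossible for distinct solutions. So the parameter map is injective.

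Now take any infinite sequence of positive pairs, and define $v_j\in\A_j^+$ by Proposition \ref{ext}. For each $i$, the values of $v_j$ on $E_i$ are independent of $j\ge i$. Since the times $a_i$ are unbounded below, (C) applies. By \eqref{det}, the whole sequence $v_j$ converges to some $u\in\A$, with $T(u)>0$ and $u=v_j$ on $E_j$ for all $j$.

If $N(u)=m$ were finite, then $u$ and $v_{m+1}$ would be two elements of $\T_{m+1}$ which agree on $E_{m+1}$. They would coincide, although their bubble numbers differ. So $u\in\A_\infty^+$ and $\Pi_{E_j}u=v_j$. Thus $u$ has the given parameters.

Finally, suppose that parameter sequences converge in the product topology. Then each $v_j$ converges, and so do the values of the solutions on each $E_j$. By (C) and \eqref{det}, the solutions converge to the one with the limiting parameters.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
The first assertion is in Lemma \ref{asym}, and the second is a case of Proposition \ref{interp}. For the third we may assume that $N(u)=\infty$ and $T(u)>0$. Then $\Pi_{E_j}u\to u$ by Theorem \ref{thm2}, and the convergence is smooth by (F2).
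\end{proof}

\section{Symmetry of type I solutions}

We use reflection in spheres, which Ye \cite{Y} applied to the Yamabe flow. We start the reflection argument at $t=-\infty$, by means of a maximum principle for sets of small measure in the spirit of \cite{BN}.

\begin{proof}[Proof of Theorem \ref{thm3}]
We may assume that the two points are the poles and that $u$ is not a contracting sphere. Write $u=(\frac{p-1}p|t|)^{\frac1{p-1}}W(\cdot,\tau)$ and $\mathcal L=c_n-\Delta$, so that
$$(W^p)_\tau=W^p-\mathcal LW,\qquad\mathcal LW\ge0 .$$
After a time translation we may assume $T(u)>0$. For $\tau\le0$ the metrics $W^{p-1}g_{S^n}$ have uniformly bounded curvature, and $W$ is bounded away from neighborhoods of the poles.

Fix a hemisphere whose boundary contains the poles. For $0<r<\frac\pi2$, let $D_r$ be the concentric ball of radius $r$. Let $W_r$ be the Kelvin transform of $W$ in $\partial D_r$, which solves the same equation. Let $J$ be the set of $r$ such that $W\le W_r$ on $D_r$ for all $\tau\le0$.

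It suffices to show that $J=(0,\frac\pi2)$. We can then let $r\to\frac\pi2$ and repeat the argument with the opposite hemisphere. This shows that $W$ is invariant under all reflections fixing the poles, for $\tau\le0$ and hence at all times.

\smallskip
\emph{Step 1.} There is $\varepsilon=\varepsilon(n)>0$ such that $r\in J$ whenever
\begin{equation}\label{small}
\int_{D_r\cap\{W>W_r\}}W^{p+1}\le\varepsilon\qquad\text{for all }\tau\ll0 .
\end{equation}
To see this, put $h=(W-W_r)_+$ and $\mu=(W^p-W_r^p)_+$ on $D_r$. By Kato's inequality, $\mu_\tau\le\mu-\mathcal Lh$. Let $\zeta\ge0$ solve $\mathcal L\zeta=\mu$ in $D_r$ with zero boundary values, and put $M=\int\mu\zeta$. Then
$$M_\tau\le2M-2\int h\mu .$$
Since $\mu\le pW^{p-1}h$, the Sobolev and H\"older inequalities and \eqref{small} give
$$M\le C\|\mu\|^2_{L^{\frac{2n}{n+2}}}\le C\varepsilon^{2/n}\int h\mu .$$
So $M_\tau\le-M$ for $\tau\ll0$, if $\varepsilon$ is small. As $M$ is bounded, it vanishes for $\tau\ll0$. It then vanishes for all $\tau\le0$, because $M_\tau\le2M$.

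\smallskip
\emph{Step 2.} By Step 1, $J$ contains all small $r$. It is clearly closed in $(0,\frac\pi2)$, so it remains to show that it is open. Suppose that $r\in J$, and that $r_i\to r$ with $r_i\notin J$. Then there are times $\tau_i\to-\infty$ at which the integral in \eqref{small}, taken for $r_i$, exceeds $\varepsilon$.

By (F2), a subsequence of $W(\cdot,\tau_i+\cdot)$ converges away from the poles to a solution $\bar W$. It is nonzero at $\tau=0$, and hence positive for $\tau\le0$ because $u_t\le0$. We have $\bar W\le\bar W_r$ on $D_r$, outside the two reflected poles. At $\tau=0$ equality holds at some point of this set, since otherwise the integrals would tend to zero by dominated convergence. By the strong maximum principle, $\bar W=\bar W_r$ for $\tau\le0$. The reflected poles are regular points of $\bar W$. Therefore $\bar W$ extends to a smooth positive solution on $S^n\times(-\infty,0]$.

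We claim that $W(\cdot,\tau_i-1)$ is uniformly bounded on $S^n$. The functions $f_i=W(\cdot,\tau_i-1)^{-\frac1{n-2}}$ are uniformly bounded above, because $\mathcal LW\ge0$. Away from the poles they converge to a smooth function $\bar f$ with $\min\bar f=2c>0$. The Schouten tensor of $f^{-4}g_{S^n}$ is
$$\tfrac12g_{S^n}+2f^{-1}\nabla^2f+2f^{-2}\big(df\otimes df-|df|^2g_{S^n}\big),$$
and its last term is nonpositive. So the curvature bound gives $\nabla^2f_i\ge-C(f_i+f_i^{-3})g_{S^n}$. The functions $\max(f_i,c)$ are thus uniformly semiconvex on $S^n$, hence uniformly Lipschitz. They converge uniformly to $\bar f$, so $f_i>c$ for large $i$. This proves the claim.

By (F2), the convergence to $\bar W$ is therefore smooth on $S^n\times(-1,0]$. Since $Q$ is monotone along $u$, it is constant along $\bar W$. Hence $\bar W$ defines metrics of constant scalar curvature, which are round by Obata's theorem \cite{O}. It follows that $Q(u(\cdot,t))\to Q_0$ as $t\to-\infty$. Then $Q\equiv Q_0$ and $u$ is a contracting sphere, which we excluded. So $J$ is open, and the proof is complete.
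\end{proof}

\end{document}
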